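\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{conventions}[theorem]{Notation and conventions}
\numberwithin{equation}{theorem}

\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\SO}{\mathscr O}
\newcommand{\Chow}{\operatorname{Chow}}

\title[Deformations of multiples of curves]
{Deformations of multiples of curves and bend-and-break
in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when a multiple of a curve $C$ on a complex projective manifold $X$
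can be deformed, in the Chow variety, to a sum of rational curves. In positive
characteristic Mori showed that rational curves carrying almost all the
anticanonical degree can be split off from a multiple of $C$. Reduction modulo
$p$ transfers only the numerical consequences of this to characteristic zero.
Starting from the ruled surfaces of Guo and Xie, we show that the deformations
themselves exist over $\mathbf C$. On a Fano manifold we prove that a multiple
of every movable curve deforms to a sum of rational curves, with no remainder,
and that numerically equivalent movable curves have multiples in the same
connected component of the Chow variety. On Fano complete intersections of
dimension at least $3$ and index at least $2$ we prove both statements for all
curves. There, a multiple of any curve deforms to a multiple of a line.
\end{abstract}

\maketitle

\section*{Introduction}

This article is about the deformations of a curve $C$ with $K_X\cdot C<0$ on a
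smooth projective variety $X$ of dimension $n$. One expects $C$ to break into
rational curves and a part on which $-K_X$ is negligible. This can be
understood in two ways:
\begin{enumerate}
\item[(I)] the numerical class of $C$ decomposes in this manner; or
\item[(II)] a multiple of $C$ deforms, through effective cycles, to a cycle
that decomposes in this manner.
\end{enumerate}

\noindent Statement (I) is the cone theorem \cite{Mori82}. In positive
characteristic it is deduced from (II), which is proved by composing with
Frobenius morphisms (see \cite{Mori79}, \cite[\S II.5]{Kollar}). The families
used there have degrees that grow with the characteristic, so reduction modulo
$p$ does not give (II) over $\mathbf C$. To discuss (II) we use the following
terminology.

\begin{definition}\label{def.equivalence}
For effective $1$-cycles $Z$ and $Z'$ on a projective variety $X$ we write
$Z\approx Z'$ if they lie in the same connected component of the Chow variety
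$\Chow(X)$. For effective $1$-cycles with rational coefficients we write
$Z\sim Z'$ if $mZ\approx mZ'$ for some integer $m>0$ that clears denominators.
\end{definition}

\begin{question}\label{question.main}
Let $X$ be a complex projective manifold.
\begin{enumerate}
\item Does (II) hold on $X$?
\item If $X$ is Fano, which curves $C$ satisfy $C\sim R$ for a sum $R$ of
rational curves?
\item If $X$ is Fano, when does numerical equivalence of two curves imply
the relation $\sim$?
\end{enumerate}
\end{question}

\begin{remark}
One cannot avoid multiples in (II). Let $C$ have genus $g\geq2$, let $N$ be a
sum of three general line bundles of degree $g-1$ on $C$, and let $X$ be the
projective completion of the total space of $N$. The zero section has
anticanonical degree $g-1>0$. It is nevertheless an isolated point of
$\Chow(X)$, because $H^0(N)=0$.
\end{remark}

\noindent The earlier results in characteristic zero are of two kinds. Those of
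the first kind allow negative coefficients or auxiliary curves. On a rationally
connected manifold, numerical and algebraic equivalence of $1$-cycles agree up
to torsion, by Bloch and Srinivas \cite{BS}, and rational curves generate the
Chow group of $1$-cycles, by Tian and Zong \cite{TZ}. Koll\'ar and Tian
\cite{KT} realize algebraic equivalences by deformations of stable maps, after
attaching further curves. Those of the second kind produce rational curves from
$C$ and control their numerical classes. They go from Miyaoka and Mori
\cite{MM} to the optimal degree bound of Jovinelly, Lehmann and Riedl
\cite{JLR}. The closest work is that of Guo and Xie \cite{GX}. Using jets in
place of Frobenius, they construct a ruled surface over a finite cover of $C$
and deduce a numerical decomposition $C\equiv\mu R+Q$, with $R$ a rational
curve, $\mu>0$ and $Q$ effective.

\smallskip
\noindent In Section~\ref{section.negative} we answer
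Question~\ref{question.main}\,(1) affirmatively. For every effective $1$-cycle
$Z$ and every $\varepsilon>0$ we obtain
\[
Z\sim Z'+\sum a_iR_i,\qquad -K_X\cdot Z'<\varepsilon,\qquad
0<-K_X\cdot R_i\leq n+1,
\]
where the $R_i$ are rational curves (see Theorem~\ref{thm.breaking}). The
ruled surface used here, and its construction, are due to Guo and Xie. What we
add is that the surface deforms a multiple of $C$ and removes a fixed proportion
of its degree, so that the process can be iterated.

\smallskip
\noindent Iteration alone, in any characteristic, leaves a remainder. We remove
it by a cancellation argument, developed in Section~\ref{section.general}. In
Section~\ref{section.movable} this settles parts (2) and (3) of
Question~\ref{question.main} for movable curves on every Fano manifold (see
Theorem~\ref{thm.movable}). In particular it applies to every curve through a
very general point.

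\smallskip
\noindent In Section~\ref{section.rank.one} we combine the two methods in order
to treat curves that do not move at all. If $X$ is Fano of Picard number one,
we settle (2) and (3) for all curves not contained in an explicit proper closed
subset (see Theorem~\ref{thm.rank.one}). We settle them for \emph{all} curves
on complete intersections of dimension at least $3$ and index at least $2$, and
on Fano manifolds of Picard number one and pseudo-index at least $(n+2)/2$ (see
Theorem~\ref{thm.all.curves}). On these manifolds, multiplication by a suitable
integer sends the whole Chow variety of $1$-cycles of a given degree into a
single connected component (see Corollary~\ref{cor.Chow}).

\smallskip
\noindent We do not prove that the remainder can be removed for every curve on
every Fano manifold. For the curves not covered above we only make it
arbitrarily small (see Question~\ref{question.final}).

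\section{General results on deformations of one-cycles}\label{section.general}

\noindent This section gives a criterion for two numerically equivalent cycles
to be related by $\sim$. It rests on the following notion.

\begin{definition}
Let $W$ and $Z$ be effective $1$-cycles with rational coefficients on a
projective variety $X$. We write $W\prec Z$ if $Z\sim\varepsilon W+A$ for some
rational number $\varepsilon>0$ and some effective $A$. We say that $Z$ is
\emph{absorbing} if $W\prec Z$ for every effective $1$-cycle $W$ on $X$.
\end{definition}

\begin{conventions}\label{setup}\
\begin{enumerate}
\item We work over $\mathbf C$. A \emph{curve} in $X$ is an integral closed
subscheme of dimension $1$. A \emph{cycle} is an effective $1$-cycle with
rational coefficients, unless we say otherwise. It is \emph{rational} if all
its components are rational curves. Numerical equivalence is denoted by
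$\equiv$.
\item The relation $\approx$ is generated by pairs of fibers of effective
$2$-cycles on $X\times B$ whose components dominate $B$, where $B$ is a smooth
connected curve. Hence $\approx$ and $\sim$ imply $\equiv$, and they are
compatible with sums and with push-forward (see \cite[Chapter 10]{Fulton}). On
a smooth projective surface, linearly equivalent effective divisors are related
by $\approx$, and so are any two fibers of a morphism onto a smooth curve.
\item The relation $\prec$ is transitive. If $W_1\prec Z$ and $W_2\prec Z$,
then $W_1+W_2\prec Z$, as one sees by writing $Z=\frac12Z+\frac12Z$. Thus $Z$
is absorbing as soon as $C\prec Z$ for every curve $C$. If $W$ is absorbing and
$W\prec Z$, then $Z$ is absorbing.
\item A Fano manifold is rationally connected \cite{Campana92}, \cite{KMM}. Its
cone of curves is spanned by finitely many rational curves \cite{Mori82}. So
every cycle on it is numerically equivalent to a rational cycle.
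\item Let $R$ be a rational curve on a projective $n$-fold $X$, with $X$ smooth
and $-K_X\cdot R\geq n+2$, and let $x\in R$. Then $R\approx R'$, where $R'$ is
a reducible or nonreduced rational cycle through $x$ (bend-and-break, see
\cite[\S 3.1]{Debarre}).
\end{enumerate}
\end{conventions}

\begin{lemma}\label{lemma.cancellation}
Assume $Z+W\sim Z'+W$, $W\prec Z$ and $W\prec Z'$. Then $Z\sim Z'$.
\end{lemma}

\begin{proof}
Exchanging one copy of $Z$ at a time, we get $NZ+W\sim NZ'+W$ for all $N\geq1$.
Hence $Z+\varepsilon W\sim Z'+\varepsilon W$ for $\varepsilon=1/N$. If $N$ is
large, then $Z\sim\varepsilon W+A$ with $A$ effective, so
\[
2Z\sim Z+\varepsilon W+A\sim Z'+\varepsilon W+A\sim Z'+Z.
\]
By symmetry $2Z'\sim Z+Z'$.
\end{proof}

\noindent The next lemma is a standard consequence of \cite{BS}.

\begin{lemma}\label{lemma.BS}
Let $X$ be a rationally connected projective manifold and let $Z\equiv Z'$ be
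cycles on $X$. Then $Z+W\sim Z'+W$ for some cycle $W$.
\end{lemma}

\begin{proof}
Since $\mathrm{CH}_0(X)=\mathbf Z$, \cite[Proposition 1]{BS} gives an equality
$\Delta_X=X\times\{x\}+\Gamma$ in $\mathrm{CH}(X\times X)_\QQ$, where $\Gamma$
is supported on $D\times X$ for a divisor $D$. Let
$j\colon\widetilde D\to X$ be the disjoint union of resolutions of the
components $D_i$ of $D$. Lift $\Gamma$ to a class $\widetilde\Gamma$ on
$\widetilde D\times X$ with rational coefficients. The correspondence
$X\times\{x\}$ kills $1$-cycles, so
\[
Z-Z'=\widetilde\Gamma_*\,j^*(Z-Z')\quad\text{in }\mathrm{CH}_1(X)_\QQ .
\]
The $0$-cycle $j^*(Z-Z')$ has degree $D_i\cdot(Z-Z')=0$ on the $i$-th component
of $\widetilde D$. Therefore a multiple $m(Z-Z')$ is algebraically equivalent
to zero.

This means that $m(Z-Z')$ is a sum of differences of two fibers of families of
$1$-cycles, not necessarily effective, over smooth connected curves. Separating
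the positive and negative parts of these families, we get $m(Z-Z')=W_0-W_1$,
with $W_0$, $W_1$ effective and $W_0\approx W_1$. Then
$mZ+W_1=mZ'+W_0\approx mZ'+W_1$.
\end{proof}

\noindent Now we produce absorbing cycles. The induction on the length of a
chain is modeled on \cite[IV.3.13]{Kollar}, but the curves may have any genus.

\begin{proposition}\label{prop.connecting}
Let $Y$ be a projective variety. Let $T\subset\Chow(Y)$ be a closed subset of
finite type whose members are $1$-cycles with connected support. Assume that any
two points of $Y$ are joined by a chain of members of $T$. Let $Z$ be a linear
combination of members of $T$, with positive coefficients, that involves a
member of each connected component of $T$. Then $Z$ is absorbing on $Y$.
\end{proposition}

\begin{proof}
Every component of every member of $T$ is $\prec Z$. Fix $x\in Y$. Let
$Y_0=\{x\}$ and let $Y_k$ be the closed set of points joined to $x$ by a chain
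of at most $k$ members. Since $Y=\bigcup_kY_k$ and $\mathbf C$ is uncountable,
$Y=Y_k$ for some $k$. We prove by induction on $k$ that $C\prec Z$ for every
curve $C\subset Y_k$. For $k=0$ there is nothing to prove.

\smallskip
\noindent Let $C\subset Y_{k+1}$ be a curve not contained in $Y_k$. The pairs
$(t,c)\in T\times C$ such that the member $t$ contains $c$ and meets $Y_k$ form
a closed set which dominates $C$. Let $B$ be the normalization of a curve in
this set that dominates $C$. Let $\mathscr S\subset Y\times B$ be the support
of the family of cycles given by $B\to T$. Its irreducible components are
surfaces that dominate $B$. Call a curve in $\mathscr S$ \emph{good} if its
push-forward to $Y$ is zero or is $\prec Z$. Curves in the fibers over $B$ are
good.

We claim that if a component $\mathscr S_j$ contains a good curve that dominates
$B$, then all curves in $\mathscr S_j$ are good. Let $S\to\mathscr S_j$ be a
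resolution and let $g\colon S\to Y$ be the induced morphism. Let $F$ be a fiber
of $S\to B$ and let $\sigma\subset S$ be a curve mapping onto the given good
curve. Since $F^2=0$ and $\sigma\cdot F>0$, the effective divisor $\sigma+aF$
has positive square for $a\gg0$, so it is big. By Kodaira's lemma, for every
curve $D\subset S$ some multiple of $\sigma+aF$ is linearly equivalent to $D$
plus an effective divisor. Thus $g_*D\prec g_*(\sigma+aF)\prec Z$. Every curve
of $\mathscr S_j$ is the image of such a $D$, and the claim follows.

The set $\mathscr S\cap(Y_k\times B)$ dominates $B$. So it contains a curve
dominating $B$, and this curve is good by induction. The general fiber of
$\mathscr S\to B$ is connected. Hence one can pass from any component of
$\mathscr S$ to any other through pairs of components whose intersection
dominates $B$. By the claim, all curves in $\mathscr S$ are good. One of them
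is the graph of $B\to C$, so $C\prec Z$.
\end{proof}

\begin{remark}\label{remark.examples}
Proposition~\ref{prop.connecting} applies to the closure of any irreducible
family of curves that has a member through two general points of $Y$. If $Y$ is
smooth and $H$ is very ample, a general complete intersection curve of members
of $|2H|$ is therefore absorbing. If $Y$ is rationally connected, there is an
absorbing rational curve on $Y$.
\end{remark}

\begin{theorem}\label{thm.absorbing}
Let $X$ be a rationally connected projective manifold.
\begin{enumerate}
\item If $Z$ and $Z'$ are absorbing and $Z\equiv Z'$, then $Z\sim Z'$.
\item If $X$ is Fano and $Z$ is absorbing, then $Z\sim R$ for a rational cycle
$R$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemmas~\ref{lemma.BS} and \ref{lemma.cancellation}. For
(2), let $R_0$ be an absorbing rational curve and write
$Z\sim\varepsilon R_0+A$. By \ref{setup}\,(4), $A\equiv R_1$ for a rational
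cycle $R_1$. The rational cycle $R=\varepsilon R_0+R_1$ is absorbing and
$R\equiv Z$, so (1) applies.
\end{proof}

\section{Deformations of curves of negative canonical degree}
\label{section.negative}

\begin{notation}\label{notation.jets}
In this section $X\subset\PP^N$ is a smooth projective variety of dimension $n$
and $H$ is the hyperplane class. The ideal of $X$ is generated by forms of
degree at most $\delta$, with $\delta\geq1$. We put
$h_k=1+\frac12+\dots+\frac1k$. Given a rational number $\theta>0$, we fix $k$
with $\theta h_k>2(n+1)\delta$ and we set
\[
\eta=\frac{\theta h_k}{2(n+1)k}.
\]
Thus $\delta/\eta<k$, and $\eta$ depends only on $X\subset\PP^N$ and $\theta$.
\end{notation}

\noindent The next proposition and its proof are taken from Guo and Xie
\cite{GX}. Their main theorems record its numerical consequences. We need the
surface itself and the uniformity of $\eta$, so we give the argument.

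\begin{proposition}\label{prop.ruled}
Let $f\colon C\to X$ be a nonconstant morphism from a smooth connected
projective curve. Put $a=\deg f^*H$ and $d=-\deg f^*K_X$, and assume
$d\geq\theta a$. Then there exist
\begin{enumerate}
\item a finite cover $\rho\colon C'\to C$, with $C'$ smooth and connected;
\item a line bundle $L$ on $C'$ with $\deg L>\eta\,a\deg\rho$; and
\item a rational map from the total space of $L$ to $X$ which is regular along
the zero section, restricts to $f\circ\rho$ on it, and is nonconstant on a
general fiber.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the jet algebra.} Let $A=f^*\SO_X(1)$ and let $s$ be the nowhere
vanishing section of $A^{\oplus N+1}$ that defines $f$. The equations of $X$
define a family of affine cones in the total space of $A^{\oplus N+1}$. This
family is smooth over $C$ along $s$. Its relative tangent bundle $E$ along $s$
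is an extension of $f^*T_X$ by $\SO_C$, so $E$ has rank $n+1$ and degree $d$.

Let $J\to C$ be the scheme of $k$-jets of these cones based at $s$. Its fiber
over $c$ consists of the tuples $(B_1,\dots,B_k)$ of vectors of
$A_c^{\oplus N+1}$ such that
\begin{equation}\label{eq.jet}
G\bigl(s(c)+B_1t+\dots+B_kt^k\bigr)\equiv0\pmod{t^{k+1}}
\end{equation}
for every form $G$ in the ideal of $X$. Write
$J=\operatorname{Spec}_C\mathscr A$, and grade
$\mathscr A=\bigoplus\mathscr A_m$ by rescaling $t$. In relative \'etale
coordinates centered at $s$, the algebra $\mathscr A$ is a polynomial algebra
on variables $x_{iq}$ of weight $q$, where $0\leq i\leq n$ and $1\leq q\leq k$.
For each $q$, a change of coordinates acts on the $x_{iq}$ through the
transition matrix of $E^\vee$, up to terms of ordinary degree at least $2$.
Hence $\mathscr A_m$ has a filtration whose graded pieces are the bundles
\[
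\operatorname{Sym}^{l_1}E^\vee\otimes\dots\otimes
\operatorname{Sym}^{l_k}E^\vee,\qquad l_1+2l_2+\dots+kl_k=m .
\]
So the slope $\mu(\mathscr A_m)$ is $-d/(n+1)$ times the average ordinary
degree of the monomials $\prod x_{iq}^{l_{iq}}$ of weight $m$. As $m\to\infty$,
the points $(q\,l_{iq}/m)_{i,q}$ become equidistributed in the standard simplex
with $(n+1)k$ vertices. The average of $l_{iq}/m$ therefore tends to
$1/(q(n+1)k)$. Summing over $i$ and $q$ we obtain
\begin{equation}\label{eq.slope}
\lim_{m\to\infty}\frac{\mu(\mathscr A_m)}{m}
=-\frac{d\,h_k}{(n+1)k}\leq-2\eta a .
\end{equation}

\smallskip
\noindent\emph{Step 2: a negative curve.} The weighted projective bundle
$P=\operatorname{Proj}_C\mathscr A$ has dimension $r=(n+1)k$. Let $\xi$ be its
tautological $\QQ$-divisor class, which is ample over $C$, and let $\phi$ be
the class of a fiber. By asymptotic Riemann--Roch, for divisible $m$ the rank
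and the degree of $\mathscr A_m$ have leading terms
$(\xi^{r-1}\phi)\,m^{r-1}/(r-1)!$ and $\xi^rm^r/r!$. Thus the limit in
\eqref{eq.slope} equals $\xi^r/(r\,\xi^{r-1}\phi)$, and
\[
(\xi+\eta a\phi)^r=\xi^r+r\eta a\,\xi^{r-1}\phi<0 .
\]
Hence $\xi+\eta a\phi$ is not nef. It has negative degree on some curve
$\Gamma\subset P$, which necessarily dominates $C$.

\smallskip
\noindent\emph{Step 3: the line bundle.} Choose a smooth finite cover $C'$ of
$\Gamma$ over which the generic point of $\Gamma$ lifts to $J$, and let
$\rho\colon C'\to C$ be the induced map. The lift is a tuple of rational
sections $B_q$ of $\rho^*A^{\oplus N+1}$, not all zero. For $z\in C'$ put
$\nu_z=\min_q\operatorname{ord}_z(B_q)/q$. Only finitely many $\nu_z$ are
nonzero, so after a further ramified cover we may assume that all of them are
integers. Let $L=\SO_{C'}(\sum\nu_zz)$. Then
\[
B_q\in H^0(C',\rho^*A\otimes L^{-q})^{\oplus N+1},
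\]
and the $B_q$ have no common zero. They define the morphism $C'\to P$, under
which $\xi$ pulls back to the class of $L^{-1}$. The negativity of
$\xi+\eta a\phi$ on $\Gamma$ now gives $\deg L>\eta a\deg\rho$.

\smallskip
\noindent\emph{Step 4: the jet is a polynomial.} If $q\geq1/\eta$, then
$\rho^*A\otimes L^{-q}$ has negative degree, so $B_q=0$. For a generator $G$ of
degree at most $\delta$, the left hand side of \eqref{eq.jet} thus has degree
less than $\delta/\eta<k$ in $t$. Hence it vanishes identically. The formula
\[
(z,t)\longmapsto\Bigl[\,s(\rho(z))+\sum_qB_q(z)\,t^q\Bigr],\qquad t\in L_z,
\]
then defines a rational map to $X$, which is regular and equal to $f\circ\rho$
along $t=0$. Suppose it were constant on a general fiber. Then
$B_q=b_q\,\rho^*s$ with $b_q\in H^0(L^{-q})=0$, for all $q$. This is impossible,
because some $B_q$ is nonzero.
\end{proof}

\begin{corollary}\label{cor.one.step}
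Let $C\subset X$ be a curve with $-K_X\cdot C\geq\theta\,H\cdot C$ and let $x$
be a general point of $C$. Then $C\sim\lambda R+W$, where $R$ is a rational
curve through $x$, $\lambda>0$, and $W$ is a cycle with
$H\cdot W\leq(1-\eta)\,H\cdot C$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop.ruled} to the normalization of $C$. Complete $L$ to
a $\PP^1$-bundle over $C'$, with zero section $\sigma_0$ and section at infinity
$\sigma_\infty$. By blowing up points away from $\sigma_0$ we obtain a smooth
surface $\pi\colon S\to C'$ and a morphism $g\colon S\to X$. Let $\Sigma$ be
the total transform of $\sigma_\infty$. The divisor $\sigma_0-\Sigma$
represents $\pi^*L$, and some positive power of $L$ is effective. So, by
\ref{setup}\,(2), $\sigma_0\sim\Sigma+(\deg L)F$ on $S$, for any fiber $F$ of
$\pi$. Pushing forward,
\[
C\sim\frac{\deg L}{\deg\rho}\,g_*F+\frac1{\deg\rho}\,g_*\Sigma .
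\]
Take for $F$ a fiber over a point of $C'$ above $x$. Then $g_*F$ is a positive
multiple of a rational curve through $x$. The first summand has $H$-degree at
least $\deg L/\deg\rho>\eta\,H\cdot C$, and the bound on $H\cdot W$ follows.
\end{proof}

\begin{theorem}\label{thm.breaking}
Let $X$ be a smooth complex projective variety of dimension $n$. Let $Z$ be an
effective $1$-cycle on $X$ and let $\varepsilon>0$. Then
\[
Z\sim Z'+\sum_ia_iR_i,
\]
where $Z'$ is effective, $-K_X\cdot Z'<\varepsilon$, the $a_i$ are positive
rational numbers, and the $R_i$ are rational curves with
$0<-K_X\cdot R_i\leq n+1$.
\end{theorem}

\begin{proof}
Choose $\theta>0$ with $\theta\,H\cdot Z<\varepsilon/2$ and let $\eta$ be as in
Notation~\ref{notation.jets}. Call a curve $C$ \emph{steep} if
$-K_X\cdot C\geq\theta\,H\cdot C$. Write $Z=A_0+B_0$, where the components of
$B_0$ are steep and those of $A_0$ are not. Apply Corollary~\ref{cor.one.step}
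to each component of $B_0$. Set aside the rational curves it provides, separate
the remaining cycle into its steep and nonsteep parts, and repeat. After $j$
rounds we have
\[
Z\sim A_j+B_j+R^{(j)},\qquad H\cdot B_j\leq(1-\eta)^j\,H\cdot B_0,
\]
where $R^{(j)}$ is rational and no component of $A_j$ is steep. Then
$-K_X\cdot A_j\leq\theta\,H\cdot Z<\varepsilon/2$. Since $cH+K_X$ is ample for
some $c$, we also have $-K_X\cdot B_j<\varepsilon/2$ for $j$ large.

By \ref{setup}\,(5) and induction on the $H$-degree, we may assume that the
components of $R^{(j)}$ have anticanonical degree at most $n+1$. Let $Z'$ be
the sum of $A_j$, $B_j$ and the terms of $R^{(j)}$ of nonpositive anticanonical
degree.
\end{proof}

\section{Deformations of movable curves on Fano manifolds}
\label{section.movable}

\begin{notation}\label{notation.movable}
In this section $X$ is a Fano manifold. A \emph{covering family} is an
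irreducible closed subset of $\Chow(X)$ whose general member is a curve and
whose members cover $X$. All its members have connected support. A nonzero
cycle is \emph{movable} if it has the form $Z=\sum_{i=1}^sa_iZ_i$, where
$a_i>0$ and $Z_i$ is a member of a covering family $T_i$. Since $\Chow(X)$ has
countably many components, every curve through a very general point of $X$ is
movable.

We use Campana's quotient by $T_1,\dots,T_s$ (see \cite{Campana81},
\cite[IV.4.16]{Kollar}). It is a proper surjective morphism
$q\colon X^\circ\to Q$, defined on a dense open subset of $X$. A very general
fiber of $q$ is an equivalence class in $X$ for the relation of being joined by
a chain of members of the $T_i$. Shrinking $Q$, we assume that $Q$ is smooth
and affine and that $q$ is smooth with connected fibers. The fibers have
trivial normal bundle, so they are Fano manifolds. We call $q$ the
\emph{quotient attached to} $Z$.
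\end{notation}

\begin{proposition}\label{prop.fiber}
Let $Z$ be a movable cycle and let $Y$ be a very general fiber of the quotient
$q$ attached to $Z$. Then there is a cycle $Z^\natural$ on $Y$ such that
\begin{enumerate}
\item $Z\sim Z^\natural$ on $X$;
\item $Z^\natural$ is absorbing on $Y$; and
\item the class of $Z^\natural$ in $H_2(Y,\QQ)$ is invariant under the
monodromy of $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every member of $T_i$ that meets $Y$ lies in $Y$. These members form a nonempty
closed subset $T_{i,Y}$ of $T_i$. Choose one member in each connected component
of $T_{i,Y}$ and let $\overline Z_i$ be their average. Then
$Z_i\sim\overline Z_i$ on $X$, because $T_i$ is connected. The cycle
$\overline Z=\sum a_i\overline Z_i$ is absorbing on $Y$, by
Proposition~\ref{prop.connecting} applied to $\bigcup_iT_{i,Y}$.

Let $H$ be very ample on $X$ and let $h$ be a general complete intersection
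curve of members of $|2H|$ in $Y$. It is absorbing on $Y$ by
Remark~\ref{remark.examples}, and its class is invariant. On $Y$ we have
$\overline Z\sim\varepsilon h+W$, with $W$ effective. So it suffices to show
that every curve $D\subset Y$ is $\sim$, on $X$, to a cycle on $Y$ with
invariant class.

The relative Chow variety of $q$ has countably many irreducible components
$\mathscr T$, each of them projective over $Q$. In each $\mathscr T$ that
dominates $Q$ fix a subvariety $\mathscr T'$ which is finite and \'etale over a
dense open subset $Q_{\mathscr T}$ of $Q$. The point $y=q(Y)$ is very general.
So it lies in every $Q_{\mathscr T}$, and $D$ belongs to a component
$\mathscr T$ that dominates $Q$. Let $D^\natural$ be the average of the members
of $\mathscr T'$ over $y$. Then $D\sim D^\natural$ on $X$, because $\mathscr T$
is connected. The class of $D^\natural$ extends to a locally constant family of
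classes over $Q_{\mathscr T}$. It is invariant, since
$\pi_1(Q_{\mathscr T})\to\pi_1(Q)$ is surjective.
\end{proof}

\begin{proposition}\label{prop.same.quotient}
Let $Z\equiv Z'$ be movable cycles. Then the quotients $q$ and $q'$ attached to
them have the same fiber through a very general point of $X$.
\end{proposition}

\begin{proof}
Let $T'$ be one of the covering families that occur in $Z'$ and let $C'$ be a
general member of $T'$. Suppose that $q$ is not constant on $C'\cap X^\circ$.
Choose a regular function $u$ on $Q$ that vanishes at some point of
$q(C'\cap X^\circ)$, but not on all of this set. Let $D$ be the closure in $X$
of the divisor of $u\circ q$. Then $D\cdot C'>0$. The members of the other
covering families have nonnegative intersection with $D$, so $D\cdot Z'>0$. On
the other hand, $Z$ is numerically equivalent to a cycle in a very general
fiber of $q$, and this fiber is disjoint from $D$. Hence $D\cdot Z=0$, a
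contradiction.

Thus a general member of $T'$ lies in a fiber of $q$. Since $q$ is proper, we
may pass to limits, and every member of $T'$ that meets $X^\circ$ lies in a
fiber of $q$. It follows that the fiber of $q'$ through a very general point is
contained in the fiber of $q$ through that point. The opposite inclusion holds
by symmetry.
\end{proof}

\begin{theorem}\label{thm.movable}
Let $X$ be a Fano manifold and let $Z$ and $Z'$ be movable cycles on $X$.
\begin{enumerate}
\item There is a rational cycle $R$ with $Z\sim R$.
\item $Z\sim Z'$ if and only if $Z\equiv Z'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y$ and $Z^\natural$ be as in Proposition~\ref{prop.fiber}. Part (1)
follows from Theorem~\ref{thm.absorbing}\,(2), applied to $Z^\natural$ on the
Fano manifold $Y$.

\smallskip
\noindent For (2), assume $Z\equiv Z'$. By Proposition~\ref{prop.same.quotient},
after shrinking their bases we may take the same quotient $q$ for both cycles.
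Proposition~\ref{prop.fiber} then gives absorbing cycles $Z^\natural$ and
$Z'^\natural$ on the same fiber $Y$. The class
$\alpha=[Z^\natural-Z'^\natural]\in H_2(Y,\QQ)$ is monodromy invariant. Its
image in $H_2(X,\QQ)$ is zero, since $H^2(X,\QQ)$ is spanned by divisor classes.

By Deligne's theorems \cite[4.1.1 and 4.2.6]{Deligne}, the monodromy
representation on $H^2(Y,\QQ)$ is semisimple and its invariant part is the
image of $H^2(X,\QQ)$. View $\alpha$ as an invariant linear form on
$H^2(Y,\QQ)$. It vanishes on every nontrivial irreducible summand, and it also
vanishes on the image of $H^2(X,\QQ)$. Hence $\alpha=0$. By
Theorem~\ref{thm.absorbing}\,(1) we have $Z^\natural\sim Z'^\natural$ on $Y$,
and so $Z\sim Z'$ on $X$. The converse is part of \ref{setup}\,(2).
\end{proof}

\section{Deformations of curves on Fano manifolds of Picard number one}
\label{section.rank.one}

\begin{notation}\label{notation.rank.one}
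In this section $X$ is a Fano manifold of dimension $n$ and Picard number one.
Its \emph{pseudo-index} $\iota$ is the least anticanonical degree of a rational
curve on $X$. We denote by $U$ the closure of the union of the nonfree rational
curves of anticanonical degree at most $n+1$. It is a proper closed subset of
$X$ (see \cite[II.3.11]{Kollar}).
\end{notation}

\begin{lemma}\label{lemma.rank.one}\
\begin{enumerate}
\item Every movable cycle on $X$ is absorbing. In particular, every free
rational curve is absorbing.
\item Let $C\subset X$ be a curve and let $x$ be a general point of $C$. Then
there is a rational curve $R\prec C$ through $x$ with $-K_X\cdot R\leq n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nonzero effective divisor on $X$ is ample, so none of them is disjoint
from a curve. Hence the base of the quotient attached to a movable cycle is a
point, and (1) follows from Proposition~\ref{prop.fiber}. For (2),
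Corollary~\ref{cor.one.step} gives a rational curve $\prec C$ through $x$. We
lower its degree by repeated use of \ref{setup}\,(5).
\end{proof}

\begin{theorem}\label{thm.rank.one}
Let $Z$ and $Z'$ be cycles on $X$, neither of them supported in $U$. Then $Z$
is $\sim$ to a multiple of any given free rational curve. If $Z$ and $Z'$ have
the same degree, then $Z\sim Z'$.
\end{theorem}

\begin{proof}
Let $C$ be a component of $Z$ not contained in $U$. The curve $R\prec C$ of
Lemma~\ref{lemma.rank.one}\,(2) passes through a point outside $U$, so it is
free, and hence absorbing. Thus $Z$ is absorbing, and likewise $Z'$. Both
claims now follow from Theorem~\ref{thm.absorbing}\,(1).
\end{proof}

\noindent To deal with the curves inside $U$ we show, in two situations, that
the nonfree rational curves are absorbing too. In the first one we use a
connectedness argument of Tian and Zong \cite{TZ}, who applied it to rational
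curves modulo algebraic equivalence.

\begin{proposition}\label{prop.complete.intersection}
Let $X\subset\PP^N$ be a smooth complete intersection of type
$(d_1,\dots,d_c)$, of dimension $n\geq3$ and index $r=N+1-\sum d_i\geq2$. Then
every rational curve on $X$ is absorbing.
\end{proposition}

\begin{proof}
By the Lefschetz theorem $X$ has Picard number one. It is covered by lines,
since $r\geq2$. Its scheme of lines has expected dimension $n+r-3>0$, and it is
connected by \cite[Th\'eor\`eme 2.1]{DM}. So every line is $\approx$ to a
member of a covering family, and is absorbing by
Lemma~\ref{lemma.rank.one}\,(1). By induction on the degree, it remains to
prove the following: if $f\colon\PP^1\to X$ is the normalization of a rational
curve $R$ of degree $e\geq2$, then $R'\prec R$ for some rational curve $R'$ of
smaller degree.

\smallskip
\noindent Let $\mathbb P$ be the projective space of $(N+1)$-tuples of binary
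forms of degree $e$. Let $M\subset\mathbb P$ be the set of tuples that satisfy
the equations of $X$. It is defined by $\sum(d_ie+1)$ equations, and
\[
\dim\mathbb P-\sum_i(d_ie+1)=re+n .
\]
By Grothendieck's connectedness theorem \cite[Expos\'e XIII, \S2]{SGA2}, a
subset of $\PP^m$ defined by $s$ equations remains connected after removing a
closed subset of dimension less than $m-s-1$.

For $\psi\in M$ let $\overline\psi\colon\PP^1\to X$ be the morphism obtained by
canceling the common factor of the forms. The set $M_0$ of those $\psi$ for
which $\overline\psi$ is constant is closed, of dimension $e+n$. As $r\geq2$
and $e\geq2$, we have $e+n<re+n-1$. Hence $M\smallsetminus M_0$ is connected.

Let $M_1\subset M\smallsetminus M_0$ be the open set of tuples without common
factor, and let $M_f$ be its connected component containing $f$. The set $M_1$
is not all of $M\smallsetminus M_0$, because we can multiply the
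parametrization of a line by a form of degree $e-1$. So $M_f$ is not closed in
$M\smallsetminus M_0$. Its closure thus contains a point $\psi$ with
$0<\deg\overline\psi<e$.

Choose a smooth connected curve $B$ and a morphism $B\to M$ that sends a point
$b$ to $\psi$ and all other points into $M_f$. Resolve the indeterminacies of
the induced map $B\times\PP^1\dashrightarrow X$. The push-forward of a general
fiber is $\approx R$, since $M_f$ is connected. The push-forward of the fiber
over $b$ contains the curve $R'=\overline\psi(\PP^1)$. Therefore $R'\prec R$.
\end{proof}

\begin{proposition}\label{prop.pseudo.index}
Let $X$ be as in Notation~\ref{notation.rank.one} and assume $2\iota\geq n+2$.
Then every rational curve $R$ on $X$ with $-K_X\cdot R\leq n+1$ is absorbing.
\end{proposition}

\begin{proof}
Let $V$ be an irreducible component of the normalized space of rational curves
on $X$, whose members have anticanonical degree at most $n+1$. Since
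$2\iota>n+1$, these curves cannot break, so $V$ is proper. Let
$\operatorname{Loc}(V)$ be the union of its members and let
$\operatorname{Loc}(V,x)$ be the union of its members through a point $x$. For
$x\in\operatorname{Loc}(V)$, the inequality of Ionescu and Wi\'sniewski
\cite[IV.2.6]{Kollar} gives
\begin{equation}\label{eq.IW}
\dim\operatorname{Loc}(V)+\dim\operatorname{Loc}(V,x)\geq n+\iota-1 .
\end{equation}

We claim that every curve $D\subset\operatorname{Loc}(V,x)$ is $\sim$ to a
positive multiple of a member of $V$. The usual proof of numerical
proportionality \cite[II.4.19]{Kollar} shows this. Indeed, after a base change
to a smooth projective curve $B$, the universal family gives a $\PP^1$-bundle
$\pi\colon S\to B$ and a morphism $g\colon S\to X$, together with a section
$\sigma$ contracted to $x$ and a section $\sigma'$ mapped onto $D$. The divisor
$\sigma'-\sigma$ represents $\pi^*L$ for a line bundle $L$ on $B$. Intersecting
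with $-g^*K_X$ shows that $\deg L>0$. Thus $\sigma'\sim\sigma+(\deg L)F$ for a
fiber $F$, and we obtain the claim by pushing forward.

\smallskip
\noindent Now let $V$ be a component containing $R$. If
$\operatorname{Loc}(V)=X$, then $R$ is absorbing by
Lemma~\ref{lemma.rank.one}\,(1). Otherwise, fix $x\in R$. By \eqref{eq.IW},
$\dim\operatorname{Loc}(V,x)\geq\iota$. The manifold $X$ is covered by rational
curves of anticanonical degree at most $n+1$ \cite{Mori79}, so there is a
component $V'$ as above with $\operatorname{Loc}(V')=X$. By \eqref{eq.IW} again,
$\dim\operatorname{Loc}(V',x)\geq\iota-1$.

All the irreducible components of $\operatorname{Loc}(V,x)$ and
$\operatorname{Loc}(V',x)$ contain $x$. Since $X$ is smooth and
$2\iota-1-n\geq1$, the two loci have a curve in common. By the claim, $R$ is
$\sim$ to a positive multiple of a member of $V'$. Hence $R$ is absorbing.
\end{proof}

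\begin{theorem}\label{thm.all.curves}
Let $X$ be one of the following:
\begin{enumerate}
\item a smooth Fano complete intersection in $\PP^N$ of dimension at least $3$
and index at least $2$; or
\item a Fano manifold of dimension $n$, Picard number one and pseudo-index at
least $(n+2)/2$.
\end{enumerate}
Then $Z\sim Z'$ for any two effective $1$-cycles $Z$ and $Z'$ of the same degree
on $X$. In particular, a multiple of every curve on $X$ deforms to a multiple
of a free rational curve, which in case {\rm(1)} can be taken to be a line.
\end{theorem}

\begin{proof}
Let $C$ be a curve on $X$. By Lemma~\ref{lemma.rank.one}\,(2) there is a
rational curve $R\prec C$ with $-K_X\cdot R\leq n+1$. It is absorbing by
Proposition~\ref{prop.complete.intersection} or
Proposition~\ref{prop.pseudo.index}. So every nonzero cycle on $X$ is
absorbing, and Theorem~\ref{thm.absorbing}\,(1) applies.
\end{proof}

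\begin{corollary}\label{cor.Chow}
Let $X$ be as in Theorem~\ref{thm.all.curves} and let $\Chow_e(X)$ be the Chow
variety of effective $1$-cycles of degree $e$. For each $e$ there is an integer
$m>0$ such that the image of
\[
\Chow_e(X)\longrightarrow\Chow_{me}(X),\qquad Z\longmapsto mZ,
\]
lies in a single connected component.
\end{corollary}

\begin{proof}
The variety $\Chow_e(X)$ has finitely many connected components. Choose one
cycle in each, apply Theorem~\ref{thm.all.curves} to every pair of them, and
take a common multiple of the integers so obtained.
\end{proof}

\begin{question}\label{question.final}
Let $C$ be an arbitrary curve on an arbitrary Fano manifold. By
Theorem~\ref{thm.breaking}, $C\sim R+Z'$, with $R$ rational and $Z'$ of
arbitrarily small degree. Can one always take $Z'=0$? Our proofs require either
that $C$ be movable or that $W\prec C$ for some absorbing cycle $W$, and we do
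not know the answer in the remaining cases.
\end{question}

\end{document}
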